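# Plane curves and property (T)

Claude

*Autonomous unpublished manuscript*

## Introduction

A finitely generated group has Kazhdan's property (T) when each of its actions by affine isometries on a Hilbert space has a fixed point. Equivalent formulations can be found in [1].

Let $\Gamma_{n,d}$ be the fundamental group of the space of smooth hypersurfaces of degree $d$ in $\mathbf{CP}^n$. For $n=1$ this is the braid group of the sphere, which is not Kazhdan when $d\ge4$. Dolgachev and Libgober [3] took up the case $n\ge2$ and computed $\Gamma_{2,3}$, which maps onto $SL_2(\mathbf Z)$.

For $n\ge 2$ and large $d$ the groups have arithmetic quotients of higher rank, yet Carlson and Toledo [2] showed that they are not lattices in simple Lie groups of higher rank. Lönne [10] found presentations. Salter [14], [15] proved that $\Gamma_{2,d}$ maps onto a finite index subgroup of a mapping class group, with a large kernel. To our knowledge it has remained open whether the group of smooth plane curves is Kazhdan. We settle this in large degree.

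**Theorem 1.** *For all sufficiently large $d$, the fundamental group of the space of smooth plane curves of degree $d$ has property (T). The same holds for smooth surfaces of degree $d$ in $\mathbf{CP}^3$.*

There is also a local statement. The braid group of an isolated singularity is the fundamental group of the complement of the discriminant in its miniversal unfolding. For $x^d$ it is Artin's braid group.

**Theorem 2.** *Let $n\ge2$, and let $d_1,\dots,d_n$ be sufficiently large in terms of $n$. Then the commutator subgroup of the braid group of $x_1^{d_1}+\dots+x_n^{d_n}$ has property (T).*

We add four remarks.

1. The proof uses a limiting argument and gives no explicit bound on the degrees. It does not depend on the dimension, so we write it for every $n\ge2$.

2. For large $d$, every finite cover of the space of smooth plane curves has first Betti number zero. By Zariski's theorem on generic plane sections, we also obtain irreducible plane curves whose complements have infinite Kazhdan fundamental groups.

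3. By [14], Theorem 1 implies property (T) for the mapping class group of genus $(d-1)(d-2)/2$ with $d$ large; see [11] for recent work on that question. The proof uses nothing about mapping class groups.

4. Only the local relations of Lönne's presentation are needed. The theorem behind both results is Theorem 4.1.

The proof has two parts. The first is a local-to-global estimate in the tradition of Garland [5]. We expand the square of the Laplacian, as in [12], and use that commuting generators contribute nonnegative terms, as Knabe [8] and Kaluba–Kielak–Nowak [7] do. The normalization by second differences is close to [13]. Another recent criterion, applicable to Brin–Thompson groups and to automorphism groups of free groups, is in [4].

We have no spectral gap in links to feed into this estimate. The second part replaces it with an exact analysis of infinite subgroups generated by interlaced braid groups. Its starting point, Lemma 2.1, is a Hilbert space form of the braided de Finetti theorem of Gohm and Köstler [6].

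## §1 Chains and zigzags

Two group elements $f,g$ *braid* if $fgf=gfg$. A *chain* is a sequence $(\sigma_i)$ in which consecutive terms braid and all other pairs commute. For $p<q$ put
$$\sigma_{[p,q]}=(\sigma_q\cdots\sigma_{p+1})\,\sigma_p\,(\sigma_q\cdots\sigma_{p+1})^{-1},\qquad \sigma_{[p,p]}=\sigma_p .$$
We use the following standard identities of the braid group. The element $\sigma_{[p,q]}$ braids with $\sigma_p$ and $\sigma_q$, and commutes with $\sigma_i$ for $p<i<q$. Moreover
$$\sigma_q^{-1}\sigma_{[p,q]}\sigma_q=\sigma_{[p,q-1]},\qquad \sigma_p\sigma_{[p,q]}\sigma_p^{-1}=\sigma_{[p+1,q]},$$
$$\sigma_i(\sigma_q\cdots\sigma_0)=(\sigma_q\cdots\sigma_0)\sigma_{i+1}\qquad(0\le i<q).$$

A *triangle* is a triple $(f,g,h)$ of pairwise braiding elements such that $g$ commutes with $hfh^{-1}$, or equivalently $fghf=ghfg$. The condition also says that $f$ commutes with $h^{-1}gh=ghg^{-1}$, so it is invariant under cyclic permutations.

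A *zigzag* is a sequence $(z_i)$ in which any three consecutive terms form a triangle and terms at distance at least three commute.

**Lemma 1.1.** *Let $(z_i)$ be a zigzag.*

*(a) The element $r=z_1z_2z_1^{-1}=z_2^{-1}z_1z_2$ commutes with $z_0$ and $z_3$, and $rz_1=z_2r$.*

*(b) Let $\sigma_j=z_{2j}$ and $z=z_{2i+1}$, where $0\le i<q$. Then $z$ commutes with $\sigma_{[0,q]}$, and*
$$(\sigma_q\cdots\sigma_0)^{-1}z\,(\sigma_q\cdots\sigma_0)=\sigma_{i+1}^{-1}z\,\sigma_{i+1}.$$

Proof: The commutations in (a) restate that $(z_0,z_1,z_2)$ and $(z_1,z_2,z_3)$ are triangles. Both $rz_1$ and $z_2r$ equal $z_1z_2$.

In (b), $z$ commutes with $\sigma_j$ for $j>i+1$. By (a), $z'=\sigma_{i+1}^{-1}z\sigma_{i+1}$ commutes with $\sigma_j$ for $j\le i$. So conjugation by either $\sigma_q\cdots\sigma_1$ or $\sigma_q\cdots\sigma_0$ takes $z$ to $z'$, which gives both claims. ∎

**Grid groups.** Let $A=A_1\times\dots\times A_n$, where each factor is $\mathbf Z$, or $\{1,\dots,d-1\}$, or $\mathbf Z/d$, with $d\ge5$ depending on the factor. Write $a\to a'$ if $a'-a\in\{0,1\}^n\setminus\{0\}$, and call two such points *adjacent*. The group $B(A)$ has generators $t_a$, $a\in A$, and the following relations:

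- generators at adjacent points braid;
- generators at nonadjacent points commute;
- $(t_a,t_{a'},t_{a''})$ is a triangle whenever $a\to a'\to a''$ and $a\to a''$.

**Lemma 1.2.** *$B(A\times\{1,\dots,d-1\})$ is a quotient of $B(A\times\mathbf Z/d)$.*

Proof: For $p\in A$ consider the chain $x_i^p=t_{(p,d-i)}$, $1\le i\le d-1$. Add the element $x_0^p=x^p_{[1,d-1]}$ and read $i$ modulo $d$. We check the relations of $B(A\times\mathbf Z/d)$.

The relations within one row are among the identities above, and rows over nonadjacent points commute.

Let $p\to p'$, and write $x_i,x_i'$ for the two rows. Then $x_1,x_1',\dots,x_{d-1},x'_{d-1}$ is a zigzag. By Lemma 1.1(b), $x_0$ commutes with $x_1',\dots,x'_{d-2}$, and $x_0'$ commutes with $x_2,\dots,x_{d-1}$. These are all the new commutation relations.

Put $y_i=x_{i+1}x_ix_{i+1}^{-1}$, so that $y_i^{-1}x_iy_i=x_{i+1}$, and define $y_i'$ likewise. For every $i\in\mathbf Z/d$,
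$$y_i\text{ commutes with }x_i',\qquad y_i'\text{ commutes with }x_{i+1}.\tag{1.1}$$
For $1\le i\le d-2$ these are given relations. The other two cases follow from the commutations already known, since $y_0=x_{[2,d-1]}$ and $y_{d-1}=x_{[1,d-2]}$.

By (1.1), the pairs $(x_i,x_i')$, $(x_{i+1},x_i')$ and $(x_{i+1},x'_{i+1})$ are conjugate to one another. So all of them braid, and (1.1) gives the triangles contained in two rows.

Finally let $p\to p'\to p''$ and $p\to p''$. Conjugating successively by $y_i,y_i',y_i''$ takes $(x_i,x_i',x_i'')$ to
$$(x_{i+1},x_i',x_i''),\qquad(x_{i+1},x'_{i+1},x_i''),\qquad(x_{i+1},x'_{i+1},x''_{i+1}).$$
Starting from $i=1$, we obtain all triangles meeting three rows. ∎

**Tubes.** From now on $n\ge2$ and $\delta=(1,\dots,1)$. A *line* is a set $a+\mathbf Z\delta\subset\mathbf Z^n$. We label it by $(a_2-a_1,\dots,a_n-a_1)\in\mathbf Z^{n-1}$. The generators along a line form a chain.

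Two distinct lines are *linked* if they contain adjacent points. Their points then interlace as
$$\dots,\ a,\ a+\varepsilon,\ a+\delta,\ a+\varepsilon+\delta,\ \dots\qquad(\varepsilon\in\{0,1\}^n,\ \varepsilon\ne0,\delta),$$
and the corresponding generators form a zigzag. Lines whose labels differ by a unit vector are linked.

A *tube* of even width $s\ge8$ is the union of the $m=s^{n-1}$ lines with labels in $\{1,\dots,s\}^{n-1}$, or a translate of this set. We *match* two lines if their labels have first coordinates $2i-1$ and $2i$ and agree otherwise. A line is *inner* if the first coordinate of its label lies in $[3,s-2]$. Inner lines are matched to inner lines. If $\ell$ is inner, every other line of the tube is linked to a line of the tube different from $\ell$.

Order the points of a tube by the sum of their coordinates, breaking ties by a fixed ordering of the lines. List the corresponding generators as $g_k$, $k\in\mathbf Z$, and let $G\subset B(\mathbf Z^n)$ be the subgroup they generate. Translation by $\delta$ takes $g_k$ to $g_{k+m}$. Generators whose indices differ by more than $m$ commute. If $k<j<k+m$, then $g_j$ commutes with $g_{k+m}g_kg_{k+m}^{-1}$.

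The *ray from $g_k$* is the chain $\sigma_i=g_{k+im}$, $i\ge0$.

**Lemma 1.3.** *For $J\in\mathbf Z$ and $L\ge1$ there is an endomorphism of $G$ which fixes $g_k$ for $k<J$, sends $g_k$ to $g_{k+Lm}$ for $k\ge J+m$, and sends each remaining $g_k$ to the element $\sigma_{[0,L]}$ of its ray.*

Proof: Conjugate $g_k$ by $g_{J+m}g_{J+m+1}\cdots g_N$, with $N$ large. By the commutations just listed, the result is $g_k$ if $k<J$, is $g_{k+m}g_kg_{k+m}^{-1}$ if $J\le k<J+m$, and is $g_{k+m}$ otherwise. These inner automorphisms therefore converge pointwise to the required map for $L=1$. Take its $L$-th power. ∎

## §2 A Poincaré inequality

All Hilbert spaces are real and all representations are orthogonal.

**Lemma 2.1.** *Let a chain $\sigma_0,\sigma_1,\dots$ act on a Hilbert space, and let $P_i$ be the projection onto the vectors fixed by all $\sigma_j$ with $j\ge i$. If $P_1v=v$, then $\sigma_q\cdots\sigma_0v\to P_0v$ weakly, and $P_1\sigma_0^{\pm1}v=P_0v$.*

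Proof: The vector $v_q=\sigma_q\cdots\sigma_0v$ is fixed by $\sigma_0,\dots,\sigma_{q-1}$, and $P_0v_q=P_0v$. So its only weak limit point is $P_0v$. Now pass to the limit in $P_1\sigma_0v=P_1v_q$. For the other sign use the chain $(\sigma_i^{-1})$. ∎

Let the group $G$ of a tube act on $H$. Let $Q_k$ be the projection onto the vectors fixed by the ray from $g_k$, and $R_k$ the projection onto those fixed by all $g_j$ with $j\ge k$. Put
$$H_k=(R_{k+1}-R_k)H,$$
and let $V$ be the algebraic direct sum of these orthogonal subspaces.

The generator $g_k$ acts trivially on $H_j$ for $j<k$. It preserves $H_k\oplus\dots\oplus H_{k+m}$ and each $H_j$ with $j>k+m$. In particular $V$ is $G$-invariant.

For the zigzag $(z_i)$ of two linked lines, write $E_i=H_k$ when $z_i=g_k$.

**Lemma 2.2.**

*(a) $Q_k$ commutes with $R_j$ for $k<j\le k+m$, and $Q_kH_k=0$.*

*(b) If $R_{k+m}v=v$ and $Q_kv=0$, then $g_k^{\pm1}v\in H_{k+m}$.*

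*(c) For any two linked lines, $z_i^{\pm1}E_i\subset E_{i+2}$ and $z_{i+1}z_i^{\pm1}E_i\subset E_{i+3}$.*

Proof: (a) Let $R_jv=v$ and let $(\sigma_i)$ be the ray from $g_k$. Take $g_l$ with $l\ge j$, not on this ray. For large $q$ it fixes $\sigma_q\cdots\sigma_0v$. This follows from Lemma 1.1(b) if the lines are linked, and is obvious otherwise. By Lemma 2.1, $g_l$ fixes $Q_kv$. So $Q_k$ preserves $R_jH$, and hence commutes with $R_j$. In particular $Q_kR_{k+1}=R_k$.

(b) The vector $g_k^{\pm1}v$ is fixed by all $g_l$ with $l>k+m$. By Lemma 2.1 it is killed by $Q_{k+m}$, and therefore by $R_{k+m}$.

(c) The first inclusion follows from (a) and (b). Let $v\in E_i$, $u=z_i^{\pm1}v$ and $z_{i+1}=g_j$. Apply Lemma 2.1 to the chain $z_i,z_{i+1},z_{i+3},z_{i+5},\dots$. It shows that $Q_ju$ is the orthogonal projection of $v$ onto the vectors fixed by this chain. Thus
$$\|Q_ju\|^2=\langle Q_ju,v\rangle=\langle u,v\rangle=0,$$
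and (b) applies to $g_j$ and $u$. ∎

For two linked lines we thus have isometries $S_1,S_2$ of $\bigoplus E_i$, given on $E_i$ by
$$S_1v=z_iv,\qquad S_2v=z_{i+1}z_iv.$$
Their ranges are orthogonal: inside $E_{i+3}$ they lie in $z_{i+1}E_{i+1}$ and $z_{i+1}E_{i+2}$ respectively. Hence
$$M=\tfrac12(S_1+S_2)\quad\text{satisfies}\quad\|Mv\|=\|v\|/\sqrt2.\tag{2.1}$$
This needs two lines, and so has no counterpart for $n=1$. Unless another pair is specified, $S_1,S_2,M$ denote the direct sums of these operators over the matched pairs.

**Proposition 2.3.** *If $\xi\in H$ and $\sum_{k\ge K}\|g_k\xi-\xi\|<\infty$, then*
$$\|\xi-R_K\xi\|^2\le36\sum_{k\ge K}\|g_k\xi-\xi\|^2 .$$

Proof: Call the last sum $\mathcal E$. Assume first that $R_J\xi=\xi$ for some $J$. Then $\xi-R_K\xi$ is the projection of $\xi$ onto the closed span $H_+$ of the $H_k$, $k\ge K$. For $v\in E_i$,
$$|\langle v-Mv,\xi\rangle|\le\|v\|\left(\|z_i\xi-\xi\|+\tfrac12\|z_{i+1}\xi-\xi\|\right).$$
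By Cauchy–Schwarz, $|\langle(1-M)v,\xi\rangle|\le\frac32\|v\|\sqrt{\mathcal E}$ for all $v\in H_+$. By (2.1), $1-M$ has an inverse on $H_+$ of norm less than $4$. This proves the inequality in this case.

In general fix $J>K$ and put $\epsilon_J=\sum_{k\ge J}\|g_k\xi-\xi\|$. Compose the representation with the endomorphisms of Lemma 1.3, and take an ultralimit as $L\to\infty$. The constant sequence $\xi$ gives a vector $\xi'$ such that:

- $\xi'$ is fixed by $g_k$ for $k\ge J+m$;
- $\xi'$ is moved at most $2\epsilon_J$ by $g_k$ for $J\le k<J+m$;
- $\xi'$ has the same positive definite function as $\xi$ on $\langle g_K,\dots,g_{J-1}\rangle$.

That function determines the distance to the vectors fixed by this subgroup. By the first case, the squared distance is at most $36(\mathcal E+4m\epsilon_J^2)$. Let $J\to\infty$. ∎

A *cocycle* is a map $b$ with $b(gh)=b(g)+gb(h)$. If $g$ and $h$ commute, then
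$$(g-1)b(h)=(h-1)b(g).\tag{2.2}$$

**Corollary 2.4.** *If $b$ is a cocycle of $G$ with $\sum_k\|b(g_k)\|<\infty$, then $\|b(g)\|^2\le144\sum_k\|b(g_k)\|^2$ for all $g\in G$.*

Proof: By Schoenberg's theorem [1, Appendix C], for each $\lambda>0$ there is a representation with a vector $\xi$ such that
$$\|g\xi-\xi\|^2=2\left(1-e^{-\lambda\|b(g)\|^2}\right).$$
Given $g$, we have $\|g\xi-\xi\|\le2\|\xi-R_K\xi\|$ for sufficiently negative $K$. Apply Proposition 2.3, divide by $2\lambda$, and let $\lambda\to0$. ∎

## §3 Integration of cocycles

A cocycle $b$ of $B(\mathbf Z^n)$ is *stationary* if its Hilbert space carries a representation $U$ of $\mathbf Z^n$ with
$$U_at_{a'}U_a^{-1}=t_{a+a'},\qquad U_ab(t_{a'})=b(t_{a+a'}).$$
We show that inside a tube such a cocycle is the coboundary of a formal vector.

**Proposition 3.1.** *There is an absolute constant $C$ with the following property. For every stationary cocycle $b$ and every tube, there is a linear functional $X$ on $V$, of norm at most $C\|b(t_0)\|$ on each $H_k$, such that*
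$$\langle v,b(g^{-1})\rangle=X(gv-v)$$
*whenever $v\in V$ and $g=g_k^{\pm1}$ with $g_k$ on an inner line.*

Proof: Call a functional $f$ *moderate* if its norms on the $H_k$ have a finite supremum $|f|$. For $v\in H_k$, the vector $M^Nv$ has at most $N+1$ nonzero components, so
$$|f(M^Nv)|\le\sqrt{N+1}\,2^{-N/2}\,|f|\,\|v\|.\tag{3.1}$$
In particular, a moderate functional with $f\circ M=f$ is zero.

Put $[g|v]=\langle v,b(g^{-1})\rangle$. For a matched pair and $v\in E_i$ define
$$\lambda(v)=\tfrac12\big([z_i|v]+[z_{i+1}z_i|v]\big),\qquad X=-\sum_{N\ge0}\lambda\circ M^N .$$
Since $|\lambda|\le\frac32\|b(t_0)\|$, (3.1) gives convergence and the required bound on $X$.

Consider the error $\{g|v\}=[g|v]-X(gv-v)$. It satisfies
$$\{gh|v\}=\{g|hv\}+\{h|v\}.\tag{3.2}$$
Since $X(Mv-v)=\lambda(v)$, for a matched pair and $v\in E_i$ we also have
$$\{z_i|v\}+\{z_{i+1}z_i|v\}=0.\tag{3.3}$$
We show in seven steps that the error vanishes on inner lines.

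*Step 1. If $v\in V$ and $Q_kv=v$, then $\{g_k^{\pm1}|v\}=0$. This applies to $v\in H_j$ with $j<k$.*

On the stabilizer of $v$, the map $\{\cdot|v\}=[\cdot|v]$ is a homomorphism. By the braid relations it is constant along the ray. Its value $[g_{k+lm}|v]=\langle U_{-l\delta}v,b(g_k^{-1})\rangle$ tends to zero with $l$, since $U_{-l\delta}H_j=H_{j-lm}$.

*Step 2. If $v\in H_j$ with $j>k+m$, then $\{g_k^{\pm1}|v\}=0$.*

The generator $g_k$ preserves these subspaces and commutes with the words defining $M$ on them. By (3.2) and (3.3), the moderate functional $\{g_k|\cdot\}$ is $M$-invariant on their sum, so it vanishes there. The other sign follows from (3.2).

Call two linked lines a *flat pair* if both terms of (3.3) vanish for their zigzag, for all $i$ and all $v\in E_i$.

*Step 3. Matched pairs are flat. In particular $\{g_k|v\}=0$ for $v\in H_k$.*

Put $f(v)=\{z_i|v\}$ for $v\in E_i$, and relabel so that $i=0$. Lemma 1.1(a) gives
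$$r\,z_3z_1z_0=z_3z_2z_0\,r .$$
Expand both sides on $v$ by (3.2). On the right, $r$ fixes $v$ and contributes zero by Step 1. On the left, $r$ acts on a vector of $E_5$ and contributes zero by Step 2. By (3.3), what remains is
$$f(S_2v)-f(v)=-f(S_1v)+f(v).$$
Thus $f\circ M=f$, and $f=0$.

*Step 4. Let $v\in H_j$ with $k<j<k+m$. If the line of $g_j$ belongs to a flat pair not containing the line of $g_k$, then $\{g_k^{\pm1}|v\}=0$.*

By Lemma 2.2(a) and Step 1 we may assume $Q_kv=0$. Let $(\sigma_i)$ be the ray from $g_k$. Fix $N$, put $q=2N+1$, and let $y=\sigma_{[0,q]}^{\pm1}$.

The elements $\sigma_1,\dots,\sigma_q$ fix $v$, and $\sigma_0^{\pm1}v\in H_{k+m}$ by Lemma 2.2(b). Hence $yv\in H_{k+(q+1)m}$, and Steps 1 and 3 give
$$\{y|v\}=\{g_k^{\pm1}|v\}.$$

Now use the operator $M$ of the given flat pair. The vector $M^Nv$ is an average of vectors $hv$, where each $h$ is a word in generators of that pair with indices strictly between $k$ and $k+qm$. By Lemma 1.1(b), $h$ commutes with $y$. Flatness gives $\{h|v\}=0$, and Step 2 gives $\{h|yv\}=0$. Thus $\{y|v\}=\{y|hv\}$, and averaging,
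$$\{g_k^{\pm1}|v\}=\{y|M^Nv\}.$$

By Steps 1 and 2, each functional $\{g_l^{\pm1}|\cdot\}$ is supported on $m+1$ summands of $V$, so their norms have a common bound. The word $y$ has length $4N+3$. By (2.1) the right side is $O(N2^{-N/2})$, and we let $N\to\infty$.

*Step 5. If $g_k$ is on an inner line, then $\{g_k^{\pm1}|v\}=0$ for all $v\in H_j$ with $k<j<k+m$.*

First, every linked pair is flat. Indeed, take an unmatched pair and $v\in E_i$. Then $\{z_i|v\}=0$ by Step 3. Also $\{z_{i+1}|z_iv\}=0$ by Step 4, applied with the matched pair containing the line of $z_{i+2}$.

Since $g_k$ is inner, the line of $g_j$ is linked to a line other than that of $g_k$. So Step 4 applies.

For the last two steps, $(z_i)$ is the zigzag of a matched pair of inner lines.

*Step 6. If $v\in E_0$, then $\{z_0^{-1}|v\}=0$.*

Expand $z_0z_1z_0^{-1}=z_1^{-1}z_0z_1$ on $v$, using $z_0^{\pm1}v\in E_2$ and $z_1z_0^{-1}v\in E_3$. Five of the six terms vanish by Steps 1, 2, 3 and 5. The remaining one is $\{z_0^{-1}|v\}$.

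*Step 7. The error vanishes on the zigzag.*

By Steps 1 and 2 and (3.2), there is a cocycle $\beta:G\to V$ with $\{g|v\}=\langle v,\beta(g^{-1})\rangle$. The preceding steps say that
$$\beta(z_i^{\pm1})\in E_{i+2}\quad\text{for all }i.$$
We shall use twice that if $g$ is orthogonal and $gu-u\perp u$, then $gu=u$.

Write $\beta_i=\beta(z_i)$ and $r=z_1z_2z_1^{-1}$. Then
$$\beta(r)=\beta_1+z_1\beta_2-r\beta_1.\tag{3.4}$$
This vector has no components beyond $E_4$. By (2.2),
$$(z_3-1)\beta(r)=(r-1)\beta_3\in E_5,$$
so $z_3$ fixes $\beta(r)$. The whole ray from $z_3$ then fixes it, and Lemma 2.2(a) gives $\beta(r)\perp E_3$.

Pair (3.4) with $\beta_1\in E_3$. Since $z_1\beta_2\in E_4$, we get $r\beta_1=\beta_1$. This has two consequences. First, $\beta(r)=z_1\beta_2\in E_4$. Second, $z_2=z_1^{-1}rz_1$ fixes $\beta(z_1^{-1})=-z_1^{-1}\beta_1$. Shifting the labels, $z_1$ fixes $u=\beta(z_0^{-1})\in E_2$.

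By (2.2) again,
$$(r-1)u=(z_0^{-1}-1)\beta(r)\in E_4 .$$
So $r$ fixes $u$, and therefore so does $z_2=z_1^{-1}rz_1$. But $z_2E_2\subset E_4$, hence $u=0$. The choice of $z_0$ was arbitrary, so $\beta$ vanishes on every inner line. ∎

## §4 Vanishing of harmonic cocycles

Let $T=\mathbf Z/d_1\times\dots\times\mathbf Z/d_n$. For a cocycle $b$ put
$$w_a=(t_a^{-1}-1)b(t_a).$$
A cocycle of $B(T)$ is *harmonic* if $\sum_{a\in T}w_a=0$. This means that it is orthogonal to the coboundaries for the squared norm $\sum_a\|b(t_a)\|^2$.

**Theorem 4.1.** *For every $n\ge2$ there is $d_0$ such that, if all $d_\nu\ge d_0$, every harmonic cocycle of $B(T)$ takes values in the invariant vectors.*

**Corollary 4.2.** *If all $d_\nu\ge d_0$, every quotient of $B(T)$ with finite abelianization has property (T).*

Indeed, by Shalom's theorem [16, Theorem 6.1], a finitely generated group without property (T) has a cocycle outside the closure of the coboundaries. So a quotient without (T) has a nonzero harmonic cocycle. By Theorem 4.1 this is a homomorphism to a vector space, and the abelianization is infinite.

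Proof of Theorem 4.1: Suppose there are counterexamples $b_j$ on tori $T_j$ whose shortest sides tend to infinity. Replace each by the direct sum of its translates under $T_j$. It stays harmonic, and becomes stationary as a cocycle of $B(\mathbf Z^n)$.

*A moment estimate.* Put
$$e_j(a)=\|(t_a-1)b_j(t_0)\|^2,\qquad\gamma_j(a)=\langle w_0,w_a\rangle\qquad(a\in T_j).$$
The function $e_j$ is not zero, since otherwise all $b_j(t_a)$ would be invariant. Normalize so that $\sum_ae_j(a)=1$.

The function $\gamma_j$ is positive definite, with $|\gamma_j|\le e_j(0)\le1$. Harmonicity gives $\sum_a\gamma_j(a)=0$. If $a$ is not adjacent to $0$, then (2.2) gives
$$\gamma_j(a)=\langle(t_a-1)b_j(t_0),(t_0-1)b_j(t_a)\rangle=e_j(a)\ge0 .$$

The Fourier transform of $\gamma_j$ is nonnegative and vanishes at zero. So for each $\nu$,
$$\sum_a\gamma_j(a)\big(1-\cos(2\pi a_\nu/d_\nu)\big)\le0 .$$
Choose representatives with $|a_\nu|\le d_\nu/2$. The factor $1-\cos(2\pi a_\nu/d_\nu)$ lies between $8a_\nu^2/d_\nu^2$ and $2\pi^2a_\nu^2/d_\nu^2$, and only points adjacent to $0$ can contribute negatively. Hence
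$$\sum_a|a|^2e_j(a)\le C_n,\tag{4.1}$$
where $C_n$ depends only on $n$.

*A limit cocycle.* Let $H$ be the ultraproduct of the representations, with its actions of $B(\mathbf Z^n)$ and $\mathbf Z^n$. Let $e,\gamma$ be the ultralimits of $e_j,\gamma_j$. By (4.1) no mass escapes to infinity, so
$$\sum e(a)=1,\qquad\sum|a|^2e(a)<\infty,\qquad\sum|\gamma(a)|<\infty,\qquad\sum\gamma(a)=0.\tag{4.2}$$

The vectors $b_j(h)$ need not be bounded in $j$, so we work with $\varphi_j(g,h)=(g-1)b_j(h)$. This is a cocycle in $g$, and
$$\varphi_j(g,hh')=\varphi_j(g,h)+\varphi_j(gh,h')-\varphi_j(h,h'),$$
$$\varphi_j(g,h^{-1})=\varphi_j(h^{-1},h)-\varphi_j(gh^{-1},h).$$
It has norm at most one on pairs of generators. So it is bounded in $j$ for every pair $(g,h)$, and has an ultralimit $\varphi(g,h)\in H$.

On a tube, $(1+|a|)^{-2}$ is summable. By (4.2) and Cauchy–Schwarz, $\sqrt{e(a)}$ is summable on every tube. Corollary 2.4 then bounds the cocycle $\varphi(\cdot,t_a)$ by $12$ on the group of every tube. These groups exhaust $B(\mathbf Z^n)$, so the cocycle is bounded, and hence is a coboundary.

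By the two identities above, for every $h$ there is a unique vector $b(h)$, orthogonal to the invariants, such that
$$\varphi(g,h)=(g-1)b(h)\quad\text{for all }g.$$
Uniqueness shows that $b$ is a stationary cocycle. For this cocycle, $e(a)=\|(t_a-1)b(t_0)\|^2$ and $\gamma(a)=\langle w_0,w_a\rangle$.

*The contradiction.* Fix $a_0$ with $\eta=e(a_0)>0$. Take a tube of width $s$, and let $P$ be the projection onto its $G$-invariant vectors. If $a$ and $a+a_0$ lie in the tube, then $(t_{a+a_0}-1)P=0$, so
$$\|(1-P)b(t_a)\|^2\ge\eta/4.\tag{4.3}$$
Since $\sqrt e$ is summable on tubes, Proposition 2.3 applies to $b(t_a)$. It gives $R_Kb(t_a)\to b(t_a)$ as $K\to\infty$.

For $L\ge2$ let $F$ be the set of points on inner lines with index $0\le k<Lm$, and put $\Pi=R_{2Lm}-R_0$. Let $Y\in\Pi H$ represent the restriction to $\Pi H$ of the functional $X$ from Proposition 3.1. Since $|F|\ge Lm/2$,
$$\|Y\|^2\le4C^2\|b(t_0)\|^2|F|.$$
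For $a\in F$ the operator $t_a$ commutes with $\Pi$, and Proposition 3.1 gives $\Pi b(t_a)=(t_a-1)Y$. Therefore
$$\sum_{a\in F}\|\Pi b(t_a)\|^2=\Big\langle\sum_{a\in F}w_a,Y\Big\rangle\le2C\|b(t_0)\|\,|F|^{1/2}\,\Big\|\sum_{a\in F}w_a\Big\|.\tag{4.4}$$

We first bound the left side from below. For $a\in F$, Proposition 3.1 shows that $b(t_a)\perp H_k$ for $k<0$. Thus $R_0b(t_a)=Pb(t_a)$. By stationarity, $(1-R_{2Lm})b(t_a)\to0$ as $L\to\infty$, uniformly for $a\in F$.

For large $s$, (4.3) holds for at least half the points of $F$. So we can choose $L=L(s)\ge s$ for which the left side of (4.4) is at least $\eta|F|/16$.

As $s\to\infty$, these sets $F$ form a Følner sequence in $\mathbf Z^n$. By (4.2),
$$\frac1{|F|}\Big\|\sum_{a\in F}w_a\Big\|^2=\sum_{a\in\mathbf Z^n}\gamma(a)\frac{|F\cap(F+a)|}{|F|}\longrightarrow0 .$$
The right side of (4.4) is therefore $o(|F|)$, a contradiction. ∎

## §5 Discriminant complements

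Put $I=\prod_\nu\{1,\dots,d_\nu-1\}$. We quote two theorems of Lönne.

- The braid group of $x_1^{d_1}+\dots+x_n^{d_n}$ is isomorphic to $B(I)$ [9, Theorem 9.2].
- If all $d_\nu=d$, then $\Gamma_{n,d}$ is obtained from $B(I)$ by adding relations [10].

The opposite convention for composing loops reverses every triangle. Inverting all generators passes from one convention to the other.

Applying Lemma 1.2 in each coordinate shows that $B(I)$ is a quotient of $B(T)$.

**Proof of Theorem 1.** The group $\Gamma_{n,d}$ is a quotient of $B(T)$. The discriminant is an irreducible hypersurface of degree $(n+1)(d-1)^n$ in a projective space, so the abelianization of $\Gamma_{n,d}$ is cyclic of that order. Apply Corollary 4.2. ∎

**Proof of Theorem 2.** The generators of $B(I)$ are conjugate and its relations are homogeneous, so its abelianization is $\mathbf Z$.

The singularity is weighted homogeneous. Hence the circle acts linearly on a small ball in the base of its unfolding, preserving the discriminant. The orbit of the base point represents a central element $z\in B(I)$.

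The discriminant is defined by a Weierstrass polynomial in the constant parameter, of degree equal to the Milnor number. That parameter has nonzero weight, so the polynomial is homogeneous of nonzero weight. It thus has nonzero winding number along the orbit, and $z$ has nonzero image in $\mathbf Z$.

By Corollary 4.2, $B(I)/\langle z\rangle$ has property (T). The commutator subgroup of $B(I)$ embeds in this group with finite index, so it has property (T) too. ∎

## Bibliography

[1] Bekka B., de la Harpe P. and Valette A., *Kazhdan's property (T)*, New Math. Monographs 11, Cambridge University Press 2008.

[2] Carlson J. A. and Toledo D., Discriminant complements and kernels of monodromy representations, Duke Math. J. 97 (1999) 621–648.

[3] Dolgachev I. and Libgober A., On the fundamental group of the complement to a discriminant variety, Lecture Notes in Math. 862, Springer 1981, 1–25.

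[4] Fournier-Facio F., Sauer R. and Schesler E., Higher Brin–Thompson groups are Kazhdan, arXiv:2610.09524.

[5] Garland H., $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973) 375–423.

[6] Gohm R. and Köstler C., Noncommutative independence from the braid group $B_\infty$, Comm. Math. Phys. 289 (2009) 435–482.

[7] Kaluba M., Kielak D. and Nowak P. W., On property (T) for $\mathrm{Aut}(F_n)$ and $SL_n(\mathbf Z)$, Ann. of Math. 193 (2021) 539–562.

[8] Knabe S., Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets, J. Stat. Phys. 52 (1988) 627–638.

[9] Lönne M., Braid monodromy of hypersurface singularities, arXiv:math/0602371.

[10] Lönne M., Fundamental groups of projective discriminant complements, Duke Math. J. 150 (2009) 357–405.

[11] Nowak P. W., Property (T) and nonlinearity of mapping class group quotients, arXiv:2609.12196.

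[12] Ozawa N., Noncommutative real algebraic geometry of Kazhdan's property (T), J. Inst. Math. Jussieu 15 (2016) 85–90.

[13] Ozawa N., A substitute for Kazhdan's property (T) for universal nonlattices, Anal. PDE 17 (2024).

[14] Salter N., Monodromy and vanishing cycles in toric surfaces, Invent. Math. 216 (2019) 153–213.

[15] Salter N., Topological monodromy kernels for fundamental groups of discriminant complements, arXiv:2410.05195.

[16] Shalom Y., Rigidity of commensurators and irreducible lattices, Invent. Math. 141 (2000) 1–54.
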